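\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Perf}{\mathbf{Perf}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

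\begin{document}
\title[Elliptic quiver varieties]{Elliptic quiver varieties:\\ Fusion along a cubic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This article constructs elliptic quiver varieties. They form a third family of algebraic symplectic varieties attached to an arbitrary quiver, next to the additive ones of Nakajima \cite{Nak} and the multiplicative ones of Crawley-Boevey--Shaw \cite{CBS}. They depend on a plane cubic $E$, and turn into the multiplicative and additive varieties when $E$ acquires a node or a cusp.

Recall the two known families. One puts a vector space $W_i$ of dimension $d_i$ at each vertex, a linear map $x_e$ along each edge, and a linear map $y_e$ in the opposite direction. The additive variety is the moduli space of solutions of
\begin{equation}\label{eq:add}
\sum_{\mathrm{head}(e)=i}x_ey_e-\sum_{\mathrm{tail}(e)=i}y_ex_e=q_i,\qquad q_i\in\C .
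\end{equation}
For the multiplicative variety (see also \cite{VdB,Yam}) one requires the maps $1+x_ey_e$ to be invertible and imposes
\begin{equation}\label{eq:mult}
\prod_{\mathrm{head}(e)=i}(1+x_ey_e)\prod_{\mathrm{tail}(e)=i}(1+y_ex_e)^{-1}=q_i,\qquad q_i\in\C^*,
\end{equation}
with the factors in any chosen order. In both cases the stable locus is symplectic of dimension $2-(d,d)$, where $(\ ,\ )$ is the Cartan form, and there are isomorphisms lifting the reflections of the Weyl group \cite{CBH,CBS}.

The problem is to find the theory in which the $q_i$ lie on an elliptic curve. Neighbouring subjects have such a third form, for example Springer theory \cite{BZN} and Coulomb branches \cite{FMP}. It is also understood that elliptic moment maps should take values in the stack of semistable bundles on the curve \cite{PTVV,Saf2}. What has been missing is the left-hand side of \eqref{eq:add} and \eqref{eq:mult}, that is, a way to combine two moment maps for the same group $\GL_n$. For tori the group law of the curve does this, and Leung--Zheng \cite{LZ} used it to define elliptic hypertoric varieties. This is the closest earlier result. In the nonabelian case there are spaces of a different origin which resemble the varieties of particular quivers, such as open del Pezzo surfaces \cite{EG,Boom} and deformed Hilbert schemes \cite{NS}, but we know of no construction for a general quiver.

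We will define moduli spaces for every quiver, dimension vector and stability condition, and prove the following.

1) They are quasi-projective. Their stable loci form a smooth family of symplectic varieties of dimension $2-(d,d)$, over a base containing all the smooth and singular Weierstrass cubics (Theorem \ref{thm:main}).

2) Over the nodal and cuspidal cubics they are exactly the varieties defined by \eqref{eq:mult} and \eqref{eq:add} (Theorem \ref{thm:deg}).

3) They admit reflection isomorphisms (Theorem \ref{thm:refl}).

4) For any $E$, indivisible $d$ and general parameters, the stable locus is nonempty if and only if $d$ is a positive root (Theorem \ref{thm:roots}).

\begin{rmk}
The isomorphisms in 2) and 3) are isomorphisms of schemes, and we do not compare symplectic forms across them. The construction uses an ordering of the half-edges at each vertex, and for smooth $E$ we do not claim that the result is independent of it.
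\end{rmk}

\section{Strategy}

Let $G=\GL_n(\C)$, with Lie algebra $\g$. Hamiltonian $G$-spaces and quasi-Hamiltonian $G$-spaces \cite{AMM} give Lagrangian morphisms to the $1$-shifted symplectic stacks $[\g/G]$ and $[G/G]$. Reduction is then Lagrangian intersection, and the sum or product of two moment maps (fusion) is composition with a Lagrangian correspondence \cite{Cal,Saf1}. So we need an elliptic version of this correspondence, rather than an elliptic multiplication of matrices.

A matrix $b$ may be encoded by the cokernel of $z-b$, a torsion sheaf on the $z$-line. Both kinds of fusion can be read off from
$$(z-b_2)(z-b_1)=z^2-(b_1+b_2)z+b_2b_1 .$$
The product compares the points $z=0$ and $z=\infty$, which are glued to make a nodal cubic. The sum is the first derivative at $z=\infty$, where the line is pinched to make a cuspidal cubic. In either case each factor $z-b_j$ becomes an inclusion of bundles on the cubic, of slopes $j-1$ and $j$. The equation at a vertex says that the first and last bundles of the resulting chain are each a sum of copies of one line bundle. All of this makes sense on a smooth cubic. (Such chains are factorisations of matrix theta functions, which were studied for another purpose by Odesskii \cite{Ode}.)

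An edge will be a pair of maps between two of the quotient sheaves, whose composite is a theta function of degree one. This too can be written in terms of short exact sequences. Since short exact sequences form a Lagrangian correspondence \cite{BD,HP1,HP2}, the whole moduli problem is then a Lagrangian intersection. Related configurations are the networks of semistable objects of \cite{HKS}, and the polygons of objects on an elliptic curve of \cite{Boom}.

For the reflections we will describe a vertex together with its edges in a second way, by one bundle of larger rank with a filtration. These filtered bundles are elliptic counterparts of Boalch's fission spaces \cite{Boa1}, which break a group to a block diagonal subgroup. The method of obtaining reflections from such a description, in which two eigenvalues are on an equal footing, is that of \cite{Boa2}.

\section{The Fusion Spaces}

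We work over $\C$. Let $E$ be a Weierstrass cubic $v^2=u^3+a_4u+a_6$, possibly singular. Its smooth locus $E^\circ$ is a group, written additively, with origin $o$. We identify it with $\Pic^0(E)$ by $a\mapsto\cO([a]-[o])$. For $p\in E^\circ$ and any sheaf $F$ we write $s:F\to F(p)$ for the natural map.

Let $\cT$ be the category of sheaves of finite length supported on $E^\circ$. Let $\cV_j$ be the category of bundles which are iterated extensions of line bundles of degree $j$. For smooth $E$ these are the semistable bundles of slope $j$. Families of sheaves are always flat, and membership of $\cT$ or $\cV_j$ is tested on geometric fibres. In a family, an expression $L\otimes W$ means that $W$ is a vector bundle on the base.

The following facts go back to \cite{Ati,FMW}.

\begin{lem}\label{lem:basic}
1) $\cV_j$ is closed under kernels, cokernels and extensions.

2) For $V\in\cV_1$ the evaluation map $\cO\otimes H^0(V)\to V$ is injective. Its cokernel $\sigma(V)$ defines an exact equivalence $\sigma:\cV_1\to\cT$, taking rank to length.

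3) The functor $R\mapsto A=\ker(\cO\otimes H^0(R)\to R)$ is an exact equivalence $\cT\to\cV_{-1}$, and $A\to\cO\otimes H^0(R)$ is the coevaluation map $A\to\cO\otimes\Hom(A,\cO)^*$.

The equivalences hold in families, and lying in $\cV_j$ is an open condition.
\end{lem}

\begin{proof}
A nonzero map between line bundles of equal degree is invertible, and 1) follows by induction on the rank.

Every line bundle of degree one is $\cO(z)$ for some $z\in E^\circ$. By induction any $V\in\cV_1$ has $H^1(V)=0$ and an injective evaluation map, with cokernel $T\in\cT$. For any bundle with these properties the connecting map $H^0(T)\to H^1(\cO)\otimes H^0(V)$ is invertible. By Serre duality this says that $V$ is the universal extension of $T$ by copies of $\cO$. The universal extension is an exact functor of $T$ taking $\cO_z$ to $\cO(z)$. So it takes values in $\cV_1$ and is inverse to $\sigma$. Thus the properties listed characterise $\cV_1$. They are open, and the constructions commute with base change. Finally 3) is the dual of 2).
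\end{proof}

Let $\cT_n$ be the stack of objects of $\cT$ of length $n$. It is $1$-shifted symplectic. Define the \emph{fusion space} $\cY_n$ to be the stack of exact sequences
$$0\to V\to V'\to T\to0,\qquad V\in\cV_1,\quad V'\in\cV_2,\quad T\in\cT,$$
in which $V$ has rank $n$.

\begin{thm}\label{thm:fusion}
The stack $\cY_n$ is smooth of dimension $n^2$, and the sheaves
$$\sigma(V),\qquad T,\qquad \sigma(V'(-o))$$
make it a Lagrangian correspondence from $\cT_n\times\cT_n$ to $\cT_n$.
\end{thm}

\begin{proof}
See the appendix.
\end{proof}

A \emph{chain} of length $k$ is a sequence of bundles $\cO\otimes W=V^0\subset\cdots\subset V^k$ with $V^j\in\cV_j$ and $T_j:=V^j/V^{j-1}\in\cT$. By Lemma \ref{lem:basic}, $\cY_n$ is the stack of chains of length two and rank $n$.

Suppose now that $E$ is singular. Let $\nu:\mathbb P^1\to E$ be the normalisation, with a coordinate $z$ identifying the group $E^\circ$ with $\C^*$ or $\C$. A bundle on $E$ with pullback $\cO\otimes W$ is given by a \emph{gluing matrix} $c$. Its sections are the $W$-valued functions $w$ such that
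\begin{align*}
w(0)&=c\,w(\infty), && c\in\GL(W)\quad\text{(node)},\\
w&=(1-c/z)\,w(\infty)+O(z^{-2}), && c\in\End(W)\quad\text{(cusp)}.
\end{align*}
The bundle is trivial exactly when $c=1$, respectively $c=0$. By triangularising $c$ one sees that $V\in\cV_j$ if and only if $\nu^*V$ is a sum of copies of $\cO(j)$.

\begin{lem}\label{lem:sing}
If $E$ is nodal (respectively cuspidal), chains starting at $\cO\otimes W$ correspond, also in families, to tuples $b_1,\dots,b_k$ in $\GL(W)$ (respectively $\End(W)$). The sheaf $T_j$ is $W$ with $z$ acting by $b_j$. If $D=\sum n_a[a]$ is a divisor of degree $k$ on $E^\circ$, then $V^k(-D)$ has gluing matrix
$$b_k\cdots b_1\prod a^{-n_a},\qquad\text{respectively}\qquad \sum b_j-\sum n_aa .$$
\end{lem}

\begin{proof}
Write $\nu^*V^j=\cO(j\infty)\otimes W_j$. The $j$th inclusion is $\alpha_jz-\beta_j$ with $\alpha_j,\beta_j:W_{j-1}\to W_j$. It is invertible at the singular point if and only if $\alpha_j$, and in the nodal case also $\beta_j$, is invertible. Use the $\alpha_j$ to identify all the $W_j$ with $W$. The inclusion then becomes $z-b_j$.

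Conversely, given the $b_j$, put $g_j=(z-b_j)\cdots(z-b_1)$. Define $V^j$ to be $g_j^{-1}(\cO\otimes W)$ on $E^\circ$ and $\cO\otimes W$ near the singular point. These constructions are mutually inverse.

The matrix $\Psi=g_k\prod(z-a)^{-n_a}$ trivialises $\nu^*V^k(-D)$, and $\Psi(\infty)=1$. So the gluing matrix is $\Psi(0)$, respectively minus the coefficient of $1/z$ in $\Psi$ at infinity.
\end{proof}

\begin{eg}
Apply the lemma with $D=k[o]$ and $k=1,2$. For a nodal cubic it gives $\cT_n=[G/G]$ and $\cY_n=[(G\times G)/G]$, and the three maps are $b_1,\ b_2,\ b_2b_1$. For a cuspidal cubic it gives $\cT_n=[\g/G]$, and the three maps are $b_1,\ b_2,\ b_1+b_2$.
\end{eg}

\begin{eg}
Let $E$ be smooth and $n=1$. The three sheaves are supported at points $z$, $w$ and $z+w$. The fibre of $\cY_1$ over $(\cO_z,\cO_w)$ consists of the nonzero elements of $\Ext^1(\cO_w,\cO(z))$. These lines form the Poincar\'e bundle on $E\times E$, up to pullbacks from the factors. So, in contrast to the singular cases, fusion is not a matter of identifying two vector spaces.
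\end{eg}

Next we need a replacement for the pair $x_e,y_e$. Let $p\in E^\circ$ and $T,T'\in\cT$. A \emph{link} from $T'$ to $T$ at $p$ is a pair of maps
$$x:T'\to T,\qquad y:T\to T'(p),\qquad\text{with}\quad yx=s,\quad xy=s .$$
(A map and its twists are denoted by the same letter.)

\begin{lem}\label{lem:edge}
Fix $V\in\cV_{j-1}$ and $V'\in\cV_j$ of equal rank, and $T'\in\cT$ of length $m$. The following data are equivalent, also in families:

a) an injection $V\to V'$ with cokernel $T\in\cT$, and a link from $T'$ to $T$ at $p$;

b) a sheaf $F$ and exact sequences
\begin{equation}\label{eq:two}
\begin{gathered}
0\to V\to F\to T'\to0,\\
0\to V'(-p)\xrightarrow{\ \kappa\ }F\to\cO_p\otimes M\to0,
\end{gathered}
\end{equation}
where $\dim M=m$.
\end{lem}

\begin{proof}
Given a), let $\pi:V'\to T$ be the projection and put $F=V'\times_TT'$, with first projection $\rho:F\to V'$. This gives the first sequence. Since $xy=s$, the pair $\kappa=(s,y\pi)$ maps $V'(-p)$ to $F$. We have $\rho\kappa=s$, so $\kappa$ is injective on every fibre of a family. Its cokernel is therefore flat, and has length $m$ by comparing degrees. Since $yx=s$ we also have $\kappa\rho=s$. Hence $s$ kills the cokernel, which is thus $\cO_p\otimes M$.

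Given b), the map $s:F(-p)\to F$ factors uniquely through $\kappa$. This defines $\rho:F\to V'$ with $\kappa\rho=s$, and then $\rho\kappa=s$ as $\kappa$ is injective. The map $\rho|_V$ is invertible away from $p$ and the support of $T'$, so it is injective with cokernel $T\in\cT$. Now $\rho$ and $\kappa$ induce a link $x,y$, and $F\to V'\times_TT'$ is invertible by the five lemma. The two constructions are mutually inverse.
\end{proof}

\section{Fission}

Fix points $p_1,\dots,p_k\in E^\circ$ and a \emph{nontrivial} line bundle $L$ of degree zero. Thus $L$ and $L^{-1}$ have no cohomology.

\begin{defn}
A \emph{zigzag} of type $(L;p)$ consists of bundles $U_0,\dots,U_k\in\cV_0$, with $U_0=\cO\otimes W$ and $U_k=L\otimes W'$, and exact sequences
$$0\to U_{j-1}\to F_j\to X_j\to0,\qquad 0\to U_j\to F_j\to\cO_{p_j}\otimes M_j\to0$$
with $X_j\in\cT$, for $1\le j\le k$. Its rank is $\dim W=\dim W'$.

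A \emph{fission bundle} of type $(L;p)$ is a bundle $Y=(L\otimes W')\oplus(\cO\otimes W'')$ with a filtration by subsheaves
$$0=A_k\subset\cdots\subset A_0=B_0\subset\cdots\subset B_k=Y$$
such that
$$A_{j-1}/A_j=\cO(-p_j)\otimes M_j,\qquad X_j:=B_j/B_{j-1}\in\cT,\qquad B_j/A_j\in\cV_0 .$$
\end{defn}

In both cases degrees show that $X_j$ has length $m_j:=\dim M_j$. By Lemma \ref{lem:edge} a zigzag is a twisted chain with a link attached to each step. A fission bundle has rank $m=\sum m_j$. It relates an object of $\cV_0$, belonging to the group $\GL_m$, to the sheaves $X_j$, belonging to the subgroup $\prod\GL_{m_j}$.

\begin{thm}\label{thm:fission}
The categories of zigzags and of fission bundles of type $(L;p)$ are equivalent, also in families. The equivalence preserves $W'$ and all the $X_j$ and $M_j$.
\end{thm}

\begin{proof}
\emph{Step 1.} Given a zigzag, let $C$ be the colimit of the diagram of injections
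$$U_0\to F_1\leftarrow U_1\to\cdots\to F_k\leftarrow U_k .$$
Let $P_j$ be the colimit of the part from $U_0$ to $U_j$, and $Q_j$ that of the part from $U_j$ to $U_k$. Pushouts preserve injections and their cokernels. So we obtain two filtrations
\begin{equation}\label{eq:bifil}
\begin{aligned}
\cO\otimes W&=P_0\subset\cdots\subset P_k=C,& P_j/P_{j-1}&=X_j,\\
L\otimes W'&=Q_k\subset\cdots\subset Q_0=C,& Q_{j-1}/Q_j&=\cO_{p_j}\otimes M_j .
\end{aligned}
\end{equation}
Since $C$ is the pushout of $P_j$ and $Q_j$ along $U_j$, they satisfy
\begin{equation}\label{eq:open}
P_j+Q_j=C,\qquad P_j\cap Q_j\in\cV_0\qquad(0\le j\le k).
\end{equation}
Conversely, given \eqref{eq:bifil} and \eqref{eq:open}, put $U_j=P_j\cap Q_j$ and $F_j=P_j\cap Q_{j-1}$. The modular law gives $P_j=P_{j-1}+F_j$ and $Q_{j-1}=Q_j+F_j$. So these sheaves form a zigzag, whose partial colimits are the $P_j$ and $Q_j$.

\emph{Step 2.} We now match the data \eqref{eq:bifil} with filtered bundles $Y$, ignoring for the moment both \eqref{eq:open} and the conditions $B_j/A_j\in\cV_0$.

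Start from \eqref{eq:bifil}. As $L$ has no cohomology, $H_j:=H^0(Q_j)=H^0(Q_j/Q_k)$. Put
$$Z_j=(L\otimes W')\oplus(\cO\otimes H_j).$$
Inclusion and evaluation give a surjection $Z_j\to Q_j$. Its kernel $A_j$ projects isomorphically onto the kernel of $\cO\otimes H_j\to Q_j/Q_k$. By Lemma \ref{lem:basic}, $A_j\to\cO\otimes H_j$ is the coevaluation map and $A_{j-1}/A_j=\cO(-p_j)\otimes M_j$. The subspace $W\subset H_0$ gives a subsheaf $\cO\otimes W\subset Z_0$ mapping isomorphically onto $P_0$, and so meeting $A_0$ in zero. Put
$$W''=H_0/W,\qquad Y=Z_0/(\cO\otimes W)=(L\otimes W')\oplus(\cO\otimes W'').$$
Then $A_0\subset Y$ and $Y/A_0=C/P_0$. Let $B_j$ be the preimage of $P_j/P_0$.

Conversely, start from $Y$. Each $A_j$ lies in $\cV_{-1}$. Put $H_j=\Hom(A_j,\cO)^*$ and define $Z_j$ as above. The projection $A_j\to L\otimes W'$ and the coevaluation embed $A_j$ in $Z_j$, and we put $Q_j=Z_j/A_j$. By Lemma \ref{lem:basic} this gives the second line of \eqref{eq:bifil}, with $H^0(Q_j)=H_j$. The projection $A_0\to\cO\otimes W''$ is the coevaluation followed by a unique linear map $H_0\to W''$. This map is onto, since $Y/A_0$ is torsion. Let $W$ be its kernel, so that $Y=Z_0/(\cO\otimes W)$. As $A_0$ embeds in $Y$, the sheaf $\cO\otimes W$ embeds in $C=Z_0/A_0$. Call its image $P_0$. Then $C/P_0=Y/A_0$, and we let $P_j$ be the preimage of $B_j/A_0$.

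Each construction recovers the sequences $0\to A_j\to Z_j\to Q_j\to0$ and the subspace $W\subset H_0$ used in the other. So they are mutually inverse.

\emph{Step 3.} The natural map $Q_j\to C/P_j$ is the composite
$$Z_j/A_j\xrightarrow{\ \alpha\ }Y/A_j\xrightarrow{\ \beta\ }Y/B_j .$$
Here $\beta$ is onto with kernel $B_j/A_j$. The kernel and cokernel of $\alpha$ are $\cO\otimes K$ and $\cO\otimes K'$, where $K$ and $K'$ are those of $H_j\to W''$. The kernel--cokernel sequence of the composite is therefore
$$0\to\cO\otimes K\to P_j\cap Q_j\to B_j/A_j\to\cO\otimes K'\to C/(P_j+Q_j)\to0 .$$
Apply part 1) of Lemma \ref{lem:basic}. If \eqref{eq:open} holds then $B_j/A_j\in\cV_0$. If $B_j/A_j\in\cV_0$, then $P_j\cap Q_j$ and $C/(P_j+Q_j)$ lie in $\cV_0$. The latter is torsion, so it vanishes and \eqref{eq:open} holds.

The constructions use only extensions, kernels of surjections, cokernels of fibrewise injective maps, and sections of sheaves with no $H^1$. These operations preserve flatness and commute with base change.
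\end{proof}

The two summands of a fission bundle play the same role, although the two ends of a zigzag do not.

\begin{cor}\label{cor:swap}
Let $L=\cO([q]-[o])$ and $p_j'=p_j+q$. Zigzags of type $(L;p)$ are equivalent, also in families, to zigzags of type $(L^{-1};p')$. The equivalence replaces $X_j$ by $X_j\otimes L^{-1}$, and the rank $n$ by $\sum m_j-n$.
\end{cor}

\begin{proof}
We have $L^{-1}(-p_j)\cong\cO(-p_j')$. So tensoring by $L^{-1}$ takes fission bundles of type $(L;p)$ to those of type $(L^{-1};p')$. It exchanges $W'$ and $W''$, whose dimensions add up to $\sum m_j$.
\end{proof}

\section{Gluing data and examples}

Let $\Gamma$ be a finite quiver with vertex set $I$ and no isolated vertices. Loops and multiple edges are allowed. Each edge $e$ has a half-edge $e^+$ at its head and a half-edge $e^-$ at its tail. Number the half-edges at the vertex $i$ as $(i,1),\dots,(i,k_i)$. The Cartan form on $\Z^I$ is the symmetric form with
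$$(d,d)=2\sum_id_i^2-2\sum_ed_{\mathrm{head}(e)}d_{\mathrm{tail}(e)} .$$

A \emph{gluing datum} consists of a cubic $E$, a point $q_i\in E^\circ$ for each vertex, a point $p_h\in E^\circ$ for each half-edge, and a line bundle $N_e=\cO([n_e]-[o])$ for each edge. (The simplest choice is $p_h=n_e=o$, but the reflections move these points.) Put
$$L_i=\cO\Big([q_i]-[o]+\sum_j[p_{(i,j)}]\Big),\qquad \iota_e(z)=p_{e^+}+p_{e^-}-z .$$
The involution $\iota_e$ extends to $E$.

\begin{defn}
A \emph{representation} of dimension $d$ consists of

1) for each vertex $i$, a chain $V_i^0\subset\cdots\subset V_i^{k_i}$ of rank $d_i$, with quotients $T_{(i,j)}$, such that
$$V_i^0=\cO\otimes W_i,\qquad V_i^{k_i}=L_i\otimes W_i' ;$$

2) for each edge $e$, a link $(x_e,y_e)$ from $T_e':=\iota_e^*T_{e^-}\otimes N_e$ to $T_{e^+}$ at $p_{e^+}$.
\end{defn}

Morphisms are maps of chains commuting with the links. Representations form an abelian category, with kernels and cokernels taken termwise. This follows from Lemma \ref{lem:basic} and the snake lemma, whose connecting maps go from torsion sheaves to bundles and so vanish.

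Fix $d\neq0$ and $\theta\in\Z^I$ with $\theta\cdot d=0$. A representation is \emph{semistable} (\emph{stable}) if $\theta\cdot d'\ge0$ ($>0$) for the dimension $d'$ of each nonzero proper subrepresentation. Let $S$ be the variety of all gluing data. It is a fibre power of $E^\circ$ over the plane of coefficients $(a_4,a_6)$. The equation $\sum d_iq_i=o$ defines a divisor $S_d\subset S$, which is smooth over this plane.

\begin{thm}\label{thm:main}
The stack of semistable representations of dimension $d$ has a good moduli space $\cM_\theta(d)$, quasi-projective over $S_d$, whose formation commutes with base change. The open subscheme $\cM^s_\theta(d)$ of stable representations is smooth over $S_d$, of relative dimension $2-(d,d)$ where nonempty, and carries an algebraic symplectic form along the fibres.
\end{thm}

\begin{proof}
See the appendix.
\end{proof}

The fibres of $\cM_\theta(d)\to S_d$ with $E$ smooth are the \emph{elliptic quiver varieties}. If $d$ is indivisible and $\theta$ is generic then every semistable representation is stable, so all the fibres are smooth. This includes framed quiver varieties, which are obtained by adding a vertex of dimension one \cite{CB}.

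\begin{thm}\label{thm:deg}
If $E$ is nodal, the fibre of $\cM_\theta(d)$ is the multiplicative quiver variety with parameters $q,\theta$. If $E$ is cuspidal, it is the additive one.
\end{thm}

\begin{proof}
Let $E$ be nodal, and write $E^\circ=\C^*$ multiplicatively. By Lemma \ref{lem:sing}, the chain at $i$ amounts to matrices $b_h\in\GL(W_i)$, one for each half-edge at $i$. The condition on $V_i^{k_i}$ is
$$\prod_h b_h/p_h=q_i,$$
with the factors in decreasing order. Over $E^\circ$, trivialise $N_e$, and trivialise $\cO(p_{e^+})$ so that $s=z/p_{e^+}-1$. The function $z$ acts on $T_{e^+}$ by $b_{e^+}$ and on $T_e'$ by $p_{e^+}p_{e^-}b_{e^-}^{-1}$. So the link equations read
$$b_{e^+}/p_{e^+}=1+x_ey_e,\qquad b_{e^-}/p_{e^-}=(1+y_ex_e)^{-1}.$$
These imply that the linear maps $x_e,y_e$ commute with $z$. Eliminating the $b_h$ leaves \eqref{eq:mult}.

If $E$ is cuspidal we take $s=z-p_{e^+}$ and find in the same way
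$$\sum_h(b_h-p_h)=q_i,\qquad b_{e^+}-p_{e^+}=x_ey_e,\qquad b_{e^-}-p_{e^-}=-y_ex_e,$$
which is \eqref{eq:add}. These identifications hold in families and respect subrepresentations. So the stacks of semistable objects agree, and hence so do their moduli spaces.
\end{proof}

Let $\eps_i$ be the basis of $\Z^I$. For a vertex $i$ without loops put
$$r_id=d-(d,\eps_i)\eps_i,\qquad (r_iq)_l=q_l-(\eps_i,\eps_l)q_i,$$
and define $r_i\theta$ by the same formula as $r_iq$. Then $r_id\cdot r_iq=d\cdot q$.

\begin{thm}\label{thm:refl}
Suppose that $i$ has no loops and $q_i\ne o$. Then there is a gluing datum on the same cubic, with parameters $r_iq$, whose category of representations is equivalent to the given one. The equivalence acts on dimension vectors by $r_i$, and identifies the corresponding fibres of $\cM_\theta(d)$ and $\cM_{r_i\theta}(r_id)$.
\end{thm}

\begin{proof}
Temporarily allow the $N_e$ to have any degree. An edge can then be reversed. Indeed, after twisting and applying $\iota_e^*$, the pair $(y_e,x_e)$ is a link from $\iota_e^*T_{e^+}\otimes\bar N_e$ to $T_{e^-}$ at $p_{e^-}$, where $\bar N_e=(\iota_e^*N_e^{-1})(-p_{e^-})$. Reversing twice restores the degree, and the construction below does not change degrees. So we may assume that all the edges at $i$ point towards $i$.

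Let $e_j$ be the edge with head $(i,j)$. Write $p_j=p_{(i,j)}$, $D_j=[p_1]+\dots+[p_j]$ and $L=\cO([q_i]-[o])$. Apply Lemma \ref{lem:edge} to the $j$th step of the chain at $i$, and twist \eqref{eq:two} by $-D_{j-1}$. This shows that the chain at $i$ together with its links is the same as a zigzag of type $(L;p)$ with
$$U_j=V_i^j(-D_j),\qquad X_j=T_{e_j}'(-D_{j-1}).$$
The sheaves $X_j$ are determined by the chains at the other vertices.

Apply Corollary \ref{cor:swap}, leaving the other chains and links alone. We obtain a representation for the datum with
$$p_{e_j^+}\mapsto p_{e_j^+}+q_i,\qquad p_{e_j^-}\mapsto p_{e_j^-}-q_i,\qquad N_{e_j}\mapsto N_{e_j}\otimes L^{j-2},\qquad q\mapsto r_iq .$$
To check this, note that the involutions $\iota_e$ and the bundles $L_l$ with $l\neq i$ are unchanged. Also $L$ is replaced by $L^{-1}$, and $\cO(D_{j-1})$ by $L^{j-1}(D_{j-1})$, so $X_j$ is replaced by $X_j\otimes L^{-1}$ as required.

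The new rank at $i$ is $\sum_jd_{\mathrm{tail}(e_j)}-d_i=(r_id)_i$. The same formula holds for subrepresentations, so the stability conditions correspond. Since the equivalence holds in families, it identifies the moduli spaces.
\end{proof}

Recall that the roots are the images, under the group generated by the $r_i$, of two kinds of vectors and their negatives. These are the $\eps_i$ for vertices without loops, and the nonzero $d\ge0$ with connected support and $(d,\eps_i)\le0$ for all $i$.

\begin{thm}\label{thm:roots}
If there is a stable representation of dimension $d$, for some gluing datum and some $\theta$, then $d$ is a positive root. Conversely let $d$ be an indivisible positive root and $E$ any cubic. Then simple representations of dimension $d$ exist for a dense open set of the gluing data on $E$ with $d\cdot q=o$.
\end{thm}

\begin{proof}
Suppose a stable representation exists. By Theorem \ref{thm:main}, $(d,d)\le2$ and the image of $\cM_\theta^s(d)$ in $S_d$ is open. Moving to a very general point of it, we may assume that
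\begin{equation}\label{eq:gen}
d'\in\Z^I,\quad d'\cdot q=o\quad\Longrightarrow\quad d'\in\mathbb Q d .
\end{equation}
We show, by induction on $\sum d_i$, that $d$ is a root whenever $(d,d)\le 2$, \eqref{eq:gen} holds, and there is an indecomposable representation of dimension $d$. The support of $d$ is connected. So we may assume $(d,\eps_i)>0$ for some $i$, which then has no loops. If $d$ is a multiple of $\eps_i$, then $d=\eps_i$ since $(d,d)\le2$. Otherwise $q_i\ne o$ by \eqref{eq:gen}. Then Theorem \ref{thm:refl} replaces $d$ by the smaller vector $r_id$ and preserves the hypotheses.

For the converse we use the following case of \cite[Theorem 1.2]{CB}: if $d$ is a positive root, $d\cdot q=0$, and $d'\cdot q\neq0$ for $0<d'<d$, then \eqref{eq:add} has a simple solution of dimension $d$. Such $q\in\C^I$ exist as $d$ is indivisible. By Theorems \ref{thm:main} and \ref{thm:deg}, the image of $\cM_0^s(d)$ in the $(a_4,a_6)$-plane is therefore an open set containing the origin. It is invariant under $(a_4,a_6)\mapsto(t^4a_4,t^6a_6)$, which replaces a cubic by an isomorphic one. So it is the whole plane. Thus the open image of $\cM_0^s(d)$ in $S_d$ meets the fibre over $E$. This fibre is irreducible, again because $d$ is indivisible.
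\end{proof}

\begin{eg}
Take one vertex with one loop, $d=1$ and $q=o$. A chain is determined by the support $z\in E$ of $T_{e^+}$, and $T_e'$ is supported at $z$ as well. As $z$ varies the lines $\Hom(T_e',T_{e^+})$ form a line bundle $K$ on $E$. The quiver variety is the surface
$$\{(x,y)\in K\oplus K^{-1}(p_{e^+})\ :\ xy=s\},$$
which is one of the basic surfaces of \cite{LZ}. It degenerates to $\{1+xy\ne0\}$ and to $\C^2$. Unlike them it maps onto $E$, and so is not rational.
\end{eg}

\begin{eg}
For an affine Dynkin quiver and its minimal imaginary root we obtain, for every $E$ and general parameters, symplectic surfaces degenerating to the ALE spaces of the same type. Next take a vertex of dimension $n$ with one loop, joined by an edge to a vertex of dimension one. This gives symplectic varieties of dimension $2n$. Over the cuspidal cubic their family contains the Calogero--Moser space and the Hilbert scheme of $n$ points in the plane.
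\end{eg}

\begin{eg}
Take one vertex with $g\ge1$ loops, with half-edges in the order $e_g^-,e_g^+,\dots,e_1^-,e_1^+$. Let $d=n$, and let $q$ have order exactly $n$, so that all representations of dimension $n$ are simple. Consider the open set where each $x_e$ is invertible. On the nodal cubic put $w_e=1+y_ex_e$. The equation becomes
$$\prod_{e}x_ew_ex_e^{-1}w_e^{-1}=q .$$
So the twisted $\GL_n$ character variety of a surface of genus $g$ is a fibre of a smooth family of symplectic varieties of dimension $2+(2g-2)n^2$. The general member is attached to an elliptic curve with a point of order $n$.
\end{eg}

\appendix
\section{Proof of Theorems \ref{thm:fusion} and \ref{thm:main}}

We first state the results used from derived symplectic geometry. Let $E$ be a family of Weierstrass cubics over an affine complex variety, with dualising sheaf trivialised by $du/v$. Forms, products and dimensions are relative to the base.

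\smallskip\noindent(A1). The derived stack $\Perf(E)$ of perfect complexes has a $1$-shifted symplectic form $\omega$. It is obtained by integrating the $2$-shifted symplectic form of $\Perf$ against the trace $R\Gamma(E,\cO)\to\cO[-1]$. See \cite[Theorems 2.5 and 2.12]{PTVV}, and \cite[\S3]{HP2} for families with singular fibres.

\smallskip\noindent(A2). Exact triangles $F'\to F\to F''$ form a Lagrangian correspondence from $\Perf(E)^2$ to $\Perf(E)$. This is obtained by integration \cite{Cal} from the same statement for $\Perf$. See \cite[\S3]{HP1} and \cite[\S3]{HP2}, and also \cite{BD}.

\smallskip\noindent(A3). The derived fibre product of two Lagrangian morphisms to a $1$-shifted symplectic stack is $0$-shifted symplectic \cite[Theorem 2.9]{PTVV}.

\smallskip
These constructions commute with base change, and so apply over $S$. Write $\omega(F)$ for the pullback of $\omega$ by a family $F$. By (A2), an exact sequence of families provides a homotopy $\omega(F)\sim\omega(F')+\omega(F'')$.

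Let $\cC\subset\Perf(E)$ be the open substack of sheaves which are locally free at the singular point. Its tangent complex $\mathbb T_\cC=R\Hom(F,F)[1]$ lies in degrees $-1,0$, so $\cC$ is smooth of dimension zero. The stacks of objects of $\cT$ and of $\cV_j$ are open in $\cC$. The stack $\cH$ of short exact sequences in $\cC$ is smooth of dimension $-\chi(F'',F')$. This equals $mn$ if $F'$ has rank $n$ and $F''\in\cT$ has length $m$. We need three observations.

\smallskip
a) \emph{If $P$ is a line bundle or $\cO_p$, the map $\phi:B\GL_n\to\cC$, $W\mapsto P\otimes W$, is canonically Lagrangian.} The complex of $r$-forms on $B\GL_n$ is $\Sym^r\g^*[-r]$. Hence the space of closed two-forms of degree one on it is contractible, giving $\omega(P\otimes W)\sim0$. In the resulting sequence
$$\g[1]\to \phi^*\mathbb T_\cC\to\g^*$$
the first map is an isomorphism on $H^{-1}$, since $\End(P)=\C$. The second is its dual, so is an isomorphism on $H^0$. Thus the sequence is an exact triangle, which is the Lagrangian condition.

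\smallskip
b) \emph{The functor $\sigma$ preserves $\omega$, and so does twisting objects of $\cV_j$ or $\cT$ by $N=\cO(D)$, where $D$ is a signed sum of sections of $E^\circ$.} By (A2) and a), the sequences
$$0\to\cO\otimes H^0(V)\to V\to\sigma(V)\to0,\qquad 0\to V\to V(p)\to V(p)|_p\to0$$
give $\omega(\sigma V)\sim\omega(V)$ for $V\in\cV_1$, and $\omega(V(p))\sim\omega(V)$ for any bundle $V$. For $T=\sigma(V)$, twisting the first sequence by $N$ gives
$$\omega(T\otimes N)\sim\omega(V\otimes N)\sim\omega(V)\sim\omega(T).$$

c) \emph{Pullback by $\iota_e$ changes the sign of $\omega$.} This follows from (A1), since $\iota_e$ changes the sign of $du/v$.

\begin{proof}[Proof of Theorem \ref{thm:fusion}]
The stack $\cY_n$ is open in $\cH$, and has dimension $n^2$. The result follows from (A2) and b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\fM\to S$ be the stack of all representations of dimension $d$.

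\smallskip
\emph{The Lagrangian intersection.} Use Lemma \ref{lem:edge} at the head of every edge. A representation is then assembled from the following pieces:
\begin{itemize}
\item for each tail $e^-=(i,j)$, a sequence $0\to V_i^{j-1}\to V_i^j\to T_{e^-}\to0$;
\item for each head $e^+=(i,j)$, two sequences
$$0\to V_i^{j-1}\to F_e\to T_e'\to0,\qquad 0\to V_i^j(-p_{e^+})\to F_e\to K_e\to0;$$
\item identifications $V_i^0=\cO\otimes W_i$, $V_i^{k_i}=L_i\otimes W_i'$ and $K_e=\cO_{p_{e^+}}\otimes M_e$.
\end{itemize}
Let $\mathbf L$ be the product of the stacks of these pieces. Its factors are open substacks of $\cH$ and classifying stacks. Let $\mathbf X$ be the product of open substacks of $\cC$ with one factor for each of the sheaves $V_i^j,T_{e^-},F_e,K_e$. Each of these sheaves occurs in exactly two pieces, up to twisting and $\iota_e^*$.

By (A2), b) and c), the three kinds of sequence are Lagrangian for the forms
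\begin{gather*}
\omega(V_i^j)-\omega(V_i^{j-1})-\omega(T_{e^-}),\\
\omega(F_e)-\omega(V_i^{j-1})+\omega(T_{e^-}),\qquad
\omega(V_i^j)+\omega(K_e)-\omega(F_e).
\end{gather*}
By a), the remaining pieces are Lagrangian for $\omega(V_i^0)$, $-\omega(V_i^{k_i})$ and $-\omega(K_e)$. Every sheaf now occurs once with each sign. So we have a Lagrangian morphism $\mathbf L\to\mathbf X\times\overline{\mathbf X}$, where the bar changes the sign of the form. By (A3) its derived intersection $\mathbf M$ with the diagonal is $0$-shifted symplectic over $S$. The classical truncation of $\mathbf M$ is $\fM$.

Since $\mathbf L$ and $\mathbf X$ are smooth, the relative tangent complex $\mathbb T$ of $\mathbf M$ lies in degrees $-1,0,1$. Its Euler characteristic is $\dim\mathbf L$, as $\dim\mathbf X=0$. A vertex contributes $-2d_i^2$ to this. An edge with dimensions $m$ at the tail and $n$ at the head contributes $m^2+2mn-m^2$. Hence
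\begin{equation}\label{eq:vdim}
\chi(\mathbb T)=-(d,d).
\end{equation}

\emph{The determinant.} We claim that $\fM\to S$ factors through the subscheme $S_d$. Consider a family over any scheme. For a half-edge $h$ at $i$, let $\delta_h$ be the class of $(\det T_h)(-d_i[p_h])$ in the relative $\Pic^0$. The chain at $i$ gives $\sum_h\delta_h=d_iq_i$. With $m,n$ as above, the sequences \eqref{eq:two} give
$$\delta_{e^+}=(\det T_e')(-m[p_{e^+}])=\iota_e^*\delta_{e^-}=-\delta_{e^-} .$$
Here we used that twisting a sheaf of rank zero does not change its determinant. Summing over all half-edges gives $\sum d_iq_i=o$.

\smallskip
\emph{The quotient.} Let $R_n$ be the scheme of sheaves $T\in\cT$ of length $n$ with a basis of $H^0(T)$. The support map $R_n\to\Sym^nE^\circ$ is affine. Indeed, for an affine open $U\subset E^\circ$, the preimage of $\Sym^nU$ is the scheme of $n$-dimensional representations of $\cO(U)$. Frame each $T_h$ in this way, and frame each $V_i^j$ with $0<j<k_i$ by twisting it into $\cV_1$ and applying $\sigma$. Choose also bases of the $W_i$ and $W_i'$. This presents $\fM$ as $[R/\mathbf G]$, where $\mathbf G$ is a product of general linear groups. The supports define an invariant map $\pi:R\to\Sigma$, where $\Sigma$ is a product over $S$ of symmetric powers of $E^\circ$.

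The map $\pi$ is affine and of finite type. To see this, note that maps between the framed sheaves form affine schemes. The link equations are closed conditions, and so is the vanishing of the composites $V\to V'\to T$ in the chains. It remains to impose exactness. \'Etale locally on $\Sigma$, choose a section $\lambda$ of $E^\circ$ avoiding the support of $T$. The complex is short exact if and only if $V_\lambda\to V'_\lambda$ is invertible and, given this, the map $H^0(V'/V)\to H^0(T)$ of bundles of equal rank is invertible. Each of these conditions is the nonvanishing of a determinant, and so preserves affineness.

Let $\xi$ be the character $\prod\det^{\theta_i}$ of the factors $\GL(W_i)$ of $\mathbf G$, and put
$$\cM_\theta(d)=\Proj_\Sigma\bigoplus_{r\ge0}(\pi_*\cO_R)^{\mathbf G,\xi^r}.$$
This is quasi-projective and is a good quotient of the $\xi$-semistable locus. It commutes with base change since $\mathbf G$ is linearly reductive.

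Orbits lie in the affine fibres of $\pi$, so King's numerical criterion \cite[\S2]{King} applies. It says that a point is semistable (stable) if and only if $\xi$ pairs nonnegatively (positively) with each nonscalar one-parameter subgroup having a limit at that point. Such a subgroup filters all the sheaves, compatibly with the maps. The graded pieces are summands of the limit, so this is a filtration by subrepresentations. Conversely any filtration by subrepresentations arises in this way, the limit being the associated graded representation. The pairing with $\xi$ is the sum of the numbers $\theta\cdot d'$ over the steps of the filtration. So these notions of (semi)stability agree with ours.

A stable representation has only scalar endomorphisms. By Luna's slice theorem, the stable locus $\fM^s$ is therefore a $\mathbb G_m$-gerbe over $\cM^s_\theta(d)$.

\smallskip
\emph{Smoothness.} At a stable point $H^{-1}(\mathbb T)=\C$. The symplectic form makes $\mathbb T$ self-dual, so $H^1(\mathbb T)=\C$ as well. Hence a smooth chart of $\mathbf M$ at this point is locally the derived zero locus of a single function $f$, on a scheme $\mathsf P$ smooth over $S$. Let $t$ be the pullback to $\mathsf P$ of a local equation of $S_d$. By the determinant relation $t=\eta f$ for some function $\eta$. But $dt\ne0$ and $f=0$ at our point, so $\eta$ is a unit there. Thus the corresponding chart of $\fM$ is locally $\mathsf P\times_SS_d$.

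It follows that $\fM^s$ and $\cM_\theta^s(d)$ are smooth over $S_d$. The tangent space to the fibre of $\cM_\theta^s(d)$ is $H^0(\mathbb T)$, which has dimension $2-(d,d)$ by \eqref{eq:vdim}.

Finally, pull back the symplectic form of $\mathbf M$ along \'etale local sections of the gerbe. This gives ordinary closed two-forms relative to $S_d$. They agree on overlaps, since any two sections are locally isomorphic. The resulting form on $\cM_\theta^s(d)$ is nondegenerate, because its value at a point is the pairing on $H^0(\mathbb T)$ induced by the self-duality of $\mathbb T$.
\end{proof}

\end{document}
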